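\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}
\newcommand{\C}{\mathbb C}\newcommand{\Q}{\mathbb Q}\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}\newcommand{\F}{\mathbb F}
\newcommand{\B}{\mathcal B}\newcommand{\cA}{\mathcal A}\newcommand{\cM}{\mathcal M}
\newcommand{\Stab}{\operatorname{Stab}}\newcommand{\End}{\operatorname{End}}
\newcommand{\ev}{\operatorname{ev}}\newcommand{\pr}{\operatorname{pr}}
\newcommand{\lla}{\langle\!\langle}\newcommand{\rra}{\rangle\!\rangle}

\title{Quiver varieties and the spectrum of the Bethe algebra}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We consider the quasi-periodic XXX model of an arbitrary quiver. Its Bethe algebra is the equivariant quantum cohomology ring of a Nakajima quiver variety. We show that the structure constants of this ring are rational functions of the twist and that the ring does not depend on the stability condition. It follows that the Bethe algebras have Weyl group symmetry.

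For real inhomogeneities, imaginary step and unitary twist (away from the poles), we show that the Bethe algebra consists of normal operators and has simple spectrum. In particular, the equivariant quantum cohomology of every Nakajima quiver variety is generically semisimple. The positivity needed for the proof comes from the Hodge--Riemann relations.
\end{abstract}

\section{Introduction}

A quantum integrable model comes with a commutative algebra of operators, the Bethe algebra, and the main problem is to describe its spectrum. For the quasi-periodic XXX model, the Bethe Ansatz expresses the eigenvalues through polynomials $y_1,\dots,y_r$ such that every root $t$ of $y_i$ satisfies
\begin{equation}\label{BAE}
\prod_{s=1}^{w_i}\frac{t-a_{is}+h/2}{t-a_{is}-h/2}\ 
\prod_{j\ne i}\left(\frac{y_j(t+h/2)}{y_j(t-h/2)}\right)^{-c_{ij}}
\frac{y_i(t-h)}{y_i(t+h)}=-z_i .
\end{equation}
Here $(c_{ij})$ is a Cartan matrix, $h$ is the step, the $a_{is}$ are the inhomogeneities and $z$ is the twist. Mukhin and Varchenko \cite[Section 7]{MV} studied this equation for simple Lie algebras. They described a reproduction procedure which makes new solutions from a given one. Assuming that it can be iterated, they showed that the Weyl group labels the results. In type $A$ they also bounded the number of solutions by the dimension of the space of states. Behind such counts lies the expectation that the spectrum is simple for generic parameters.

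For example, in the case of $sl_2$ equation \eqref{BAE} comes from the identity
\[
z\,y(x+h/2)\,\tilde y(x-h/2)-y(x-h/2)\,\tilde y(x+h/2)=(z-1)\prod_s(x-a_s)
\]
for two monic polynomials $y,\tilde y$. Reproduction exchanges $y$ and $\tilde y$ and inverts $z$. Let $h$ be imaginary, the $a_s$ real and $|z|=1$, $z\neq1$. Then the identity is invariant under complex conjugation, and by a theorem of Mukhin, Tarasov and Varchenko \cite{MTV2} all its solutions are real.

An XXX model exists for every quiver. Following a prediction of Nekrasov and Shatashvili \cite{NS}, Maulik and Okounkov \cite{MO} realized its space of states as the equivariant cohomology of a Nakajima quiver variety. They showed that its Hamiltonians, the qKZ and trigonometric Casimir operators, are operators of quantum multiplication. The relation with \eqref{BAE} and its analogs is developed in \cite{AO}; for type $A$ see \cite{GRTV}. Accordingly, by the \emph{Bethe algebra} we mean the algebra of all operators of quantum multiplication. By definition its structure constants are formal series in $z$, and they depend on a stability condition.

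We prove the following statements for all quivers and all dimension vectors.
\begin{itemize}
\item The structure constants are rational functions of $z$, and the Bethe algebra does not depend on the stability condition (Theorem \ref{flop}). This is the crepant transformation conjecture for small quantum cohomology rings and changes of stability of quiver varieties.
\item If $h$ is imaginary, the other equivariant parameters are real, and $z$ is a point of the unit torus which is not a pole, then the Bethe algebra is a commutative $C^*$-algebra with simple spectrum (Theorem \ref{real}).
\item The equivariant quantum cohomology of every quiver variety is generically semisimple, even if only the scaling action is used (Corollary \ref{ss}).
\item For a quiver without loops, each simple reflection gives an isomorphism of Bethe algebras which changes the weight and the twist as reproduction does (Theorem \ref{weyl}).
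\end{itemize}

Semisimplicity has been expected in general, see \cite[Chapter 1]{MO}. It is the hypothesis of the Givental--Teleman classification in higher genus \cite{Te}. When the torus has isolated fixed points, as for quivers of type $A$ and for Hilbert schemes of points in the plane \cite{OP}, semisimplicity for generic equivariant parameters is visible already at $z=0$. In general the fixed loci have positive dimension and the ring at $z=0$ has nilpotents. For multiplication by divisors, rationality follows from the explicit formula of \cite{MO}, but divisors are not known to generate the ring. Invariance of the quantum product under flops is known in special cases, such as Mukai flops \cite{LLW} and toric complete intersections \cite{CIJ}.

The proof has two parts. First we add auxiliary sites to the chain. The qKZ operators of these sites are rational in $z$ and independent of the stability, and they generate a block of the Bethe algebra of the longer chain. When the new sites go to infinity, this block tends to the original Bethe algebra. Then we combine a change of stability with transposition of matrices and obtain an antilinear involution of the Bethe algebra. The Hodge--Riemann relations show that the associated Hermitian form is definite.

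The idea of deducing simplicity from a cyclic vector and a definite form comes from the work of Mukhin, Tarasov and Varchenko around the Shapiro conjecture \cite{MTV1}. It was applied to Gaudin models of simple Lie algebras in \cite{FFR,Ry,IKR}. Our localization argument follows Givental \cite{Gi} and Brown \cite{Br}, see also \cite{FL,IK}. Our involution is modeled on the bar involution in \cite{VV}. Hodge--Riemann relations in localized equivariant cohomology were used by Williamson \cite{Wi}.

We do not locate the poles of the structure constants, and we do not prove that divisors alone separate the eigenlines. Nor do we claim that every eigenline comes from a solution of \eqref{BAE} with distinct roots.

Section \ref{def} collects definitions and known results. In Section \ref{stab} we compare different stability conditions and state Theorem \ref{flop}, which is proved in Section \ref{pf}. Section \ref{reality} treats reality and simplicity of the spectrum, and Section \ref{W} the Weyl group.

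\section{Quiver varieties and Bethe algebras}\label{def}

\subsection{Quiver varieties}
Fix a finite quiver with vertices $1,\dots,r$. Loops and multiple edges are allowed. Fix $v,w\in\Z^r_{\ge0}$ and vector spaces $V_i,W_i$ of dimensions $v_i,w_i$. Consider collections of linear maps
\[
B_e:V_i\to V_j,\quad B_e^*:V_j\to V_i,\quad p_i:W_i\to V_i,\quad q_i:V_i\to W_i,
\]
where $e:i\to j$ runs over the edges. The group $G=\prod GL(V_i)$ acts with moment map $\mu=\sum[B_e,B_e^*]+\sum p_iq_i$.

A \emph{stability} is a vector $\theta\in\R^r$ whose coordinates are linearly independent over $\Q$. Every chamber of generic stability conditions contains such vectors. The \emph{quiver variety} is
\[
M=M_\theta(v,w)=\mu^{-1}(0)/\!/_\theta\, G .
\]
The spaces $V_i$ descend to vector bundles on $M$, and we choose signs so that $\sum\theta_ic_1(V_i)$ is ample. We call $\theta$ \emph{positive} if all $\theta_i>0$. In that case a collection is stable if and only if the images of the $p_i$ generate $\bigoplus V_i$ under the maps $B_e,B_e^*$.

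The torus $T=\C^\times\times T_0$ acts on $M$. The first factor scales all the maps, with weight $h/2$. The factor $T_0$ consists of the diagonal matrices in $\prod GL(W_i)$ and of one circle for each edge $e$, acting on $B_e$ and $B_e^*$ with opposite weights. We write $H^*_T(pt)=\Q[h,a]$, where $a$ is the list of parameters of $T_0$. By the \emph{degree} of a cohomology class we mean half of the usual degree.

We use two facts.
\begin{itemize}
\item[(N1)] If nonempty, $M$ is smooth and connected, with a symplectic form of weight $h$. The map $\pi$ from $M$ to the affine cone $M_0=\mu^{-1}(0)/\!/G$ is projective and is semismall onto its image \cite{N1,CB,Ka,BL}.
\item[(N2)] The algebra $H^*_T(M)$ is free over $\Q[h,a]$ and is generated by the Chern classes of the $V_i$ \cite{MN}.
\end{itemize}

Let $K$ be a field of characteristic zero. We call values $h,a\in K$ \emph{admissible} if $h$ is not a rational linear combination of the $a$'s. Examples are independent indeterminates, and a nonzero imaginary $h$ with real $a$. For admissible values put $H(M)=H^*_T(M)\otimes_{\Q[h,a]}K$. The locus $M^{\C^\times}$ is compact, and the weights of its normal bundle are nonzero in $K$. Hence localization defines a perfect pairing $\langle\alpha,\beta\rangle=\int_M\alpha\beta$ on $H(M)$.

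\subsection{The definition of the Bethe algebra}
For a curve in $M$, let $d=(d_1,\dots,d_r)$ be the degrees of the bundles $V_i$ on it. Let $\F=\F_\theta$ be the field of series $\sum_{d\in\Z^r}c_dz^d$ over $K$ which, for every $N$, have finitely many nonzero terms with $\theta\cdot d\le N$. It contains $K(z)$. The genus zero Gromov--Witten invariants define a symmetric trilinear form $C^M$ and the quantum product $\star$ on $H(M)\otimes\F$:
\[
C^M(\alpha,\beta,\gamma)=\langle\alpha\star\beta,\gamma\rangle=\sum_d z^d\,\langle\alpha,\beta,\gamma\rangle_{0,3,d}\, .
\]
The structure constants in a basis of $H_T^*(M)$ are series in $z$ with coefficients in $\Q[h,a]$. For positive $\theta$ they are power series in $z_1,\dots,z_r$. The \emph{Bethe algebra} of $M$ is the algebra of all operators $\alpha\,\star$.

For any symmetric trilinear form $C$, let $\B(C)$ be the set of operators $Y$ such that $C(Y\alpha,\beta,\gamma)=C(\alpha,Y\beta,\gamma)$ for all $\alpha,\beta,\gamma$.

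\begin{lem}\label{cent}
The Bethe algebra of $M$ is $\B(C^M)$. Suppose that, after an extension of scalars, $C^M$ is a direct sum of forms $C_k$ on subspaces $H_k$. Then the projections onto the $H_k$ belong to $\B(C^M)$, and $\B(C^M)=\bigoplus\B(C_k)$ with $\dim\B(C_k)=\dim H_k$.
\end{lem}
\begin{proof}
Operators of multiplication lie in $\B(C^M)$ by associativity. Conversely, setting $\alpha=1$ gives $Y\beta=(Y1)\star\beta$. The projections satisfy the defining identity. So they are multiplications by idempotents, and each $H_k$ is a direct factor of the ring.
\end{proof}

\subsection{Stable envelopes and qKZ operators}
Split the framing into two sums of coordinate lines, $W=W'\oplus W''$. Let $A=\C^\times$ scale $W''$, and let $u$ be its equivariant parameter, treated as a new indeterminate. The components of $M^A$ are the nonempty products
\[
F=M_\theta(v',w')\times M_\theta(v'',w''),\qquad v'+v''=v .
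\]
The normal bundle of $F$ is $N=N_+\oplus N_-$, where $A$ acts on $N_\pm$ with weight $\pm1$. The two summands are dual up to a character. Denote their common rank by $\nu(F)$. By (N1), any two such components $F,F'$, possibly for different stabilities, satisfy
\begin{equation}\label{dim}
\dim F\times_{M_0}F'\le(\dim F+\dim F')/2 .
\end{equation}

Let $\Stab_\pm:H(M^A)\otimes K[u]\to H(M)\otimes K[u]$ be the stable envelopes of \cite{MO} for the two chambers. The sign $+$ refers to the attracting directions $N_+$. We use the standard polarization, whose sign on $F$ depends on $v',v''$ but not on $\theta$. We need the following properties, see \cite[Chapters 3 and 4]{MO}.
\begin{itemize}
\item[(S1)] There are signs $\epsilon_F$, common to both chambers, such that for $\alpha\in H(F')$
\[
\Stab_\pm(\alpha)|_F=\epsilon_F\,u^{\nu(F)}\big(\delta_{FF'}\,\alpha+O(1/u)\big).
\]
\item[(S2)] Up to a sign on each component, $\Stab_-^{-1}$ is adjoint to $\Stab_+$. If the attracting set of $F$ is closed, then on $H(F)$ the map $\pm\Stab_+$ is pull-back to that set followed by push-forward to $M$.
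\item[(S3)] $\Stab_\pm$ is given by a Lagrangian cycle in $M\times M^A$. It is the specialization of the attracting correspondence in an affine deformation of $M$, taken with the signs of the polarization \cite[Theorem 3.7.4]{MO}.
\end{itemize}

\begin{theorem}[{\cite[Section 8.3 and Theorem 9.3.1]{MO}}]\label{qkz}
There are signs, depending only on the quiver and on $v,w$, with the following property. Put $\tilde z_i=\pm z_i$, and let $\tilde z^{v''}$ act on the cohomology of each component of $M^A$ by the indicated monomial. Then
\[
S=\Stab_+\circ\,\tilde z^{v''}\circ\Stab_-^{-1}
\]
is an operator of quantum multiplication.
\end{theorem}

In the basis given by $\Stab_+$, the operator $S$ is $\tilde z^{v''}$ times the $R$-matrix. We call $S$ the \emph{qKZ operator} of $W''$.

\section{Change of stability}\label{stab}

The varieties $\mu^{-1}(t\cdot\mathrm{id})/\!/_\theta\,G$, $t\in\C$, form a smooth family. For $t\ne0$ all points are stable, so the fiber is an affine variety $M(t)$ which does not depend on $\theta$. Given two stabilities $\theta,\theta'$, specialize the diagonal of $M(t)\times M(t)$ to $t=0$. The result is a $T$-invariant cycle in $M_{\theta'}\times_{M_0}M_\theta$. It defines a $\Q[h,a]$-linear map of degree zero,
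\[
\Phi=\Phi_{\theta'\theta}:H^*_T(M_\theta)\to H^*_T(M_{\theta'}).
\]
The same construction for the fixed loci gives a map $\Phi^A$. It preserves $v''$ and is equal to $\Phi\otimes\Phi$ on each component.

\begin{lem}\label{phi}
\begin{itemize}
\item[(i)] The map $\Phi_{\theta\theta'}$ is both inverse and adjoint to $\Phi_{\theta'\theta}$.
\item[(ii)] For any polynomial $f$ in the Chern classes of the $V_i$ we have $\Phi(f)\equiv f \pmod h$. In particular, $\Phi(1)=1$.
\item[(iii)] $\Phi\circ\Stab_\pm=\Stab_\pm\circ\,\Phi^A$. Hence $\Phi$ intertwines the qKZ operators of $M_\theta$ and $M_{\theta'}$.
\end{itemize}
\end{lem}
\begin{proof}
For $t\neq0$ the correspondences defining $\Phi$ and $\Phi^A$ are diagonals, and all the identities are trivial. Specialization commutes with convolution \cite[Theorem 2.7.23]{CG}. This proves (ii), because $T_0$ acts on each fiber and the $V_i$ extend to the family. Together with (S3), it proves (i) and (iii) as identities of classes in ordinary Borel--Moore homology.

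These classes have the top dimension allowed by their supports, so the identities hold $T$-equivariantly. For (i) this follows from \eqref{dim} with $W''=0$. For (iii), fix a component $F$ of $M_\theta^A$. Both sides are supported on the pairs $(x,y)\in M_{\theta'}\times F$ such that $x$ is attracted to a point of some component $F'$ lying over $\pi(y)$. By \eqref{dim}, this set has dimension at most
\[
\nu(F')+(\dim F'+\dim F)/2=(\dim M+\dim F)/2,
\]
which is the dimension of the two cycles.
\end{proof}

\begin{theorem}\label{flop}
For any admissible $h,a$, the structure constants of the quantum product on $H(M_\theta(v,w))$ belong to $K(z)$. For any two stabilities, the map
\[
\Phi:H(M_\theta)\otimes K(z)\to H(M_{\theta'})\otimes K(z)
\]
is an isomorphism of rings which preserves the pairing.
\end{theorem}

\section{Proof of Theorem \ref{flop}}\label{pf}

\subsection{Auxiliary sites}
Let $M=M_\theta(v,w)$ and $D=\dim H(M)$. By Lemma \ref{phi}, $D$ does not depend on $\theta$. Choose an even integer $L\ge D$ and add $L$ framing lines at every vertex:
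\[
X=M_\theta(v,w+w''),\qquad w''=(L,\dots,L).
\]
The new lines $W_{ij}$, $1\le i\le r$, $1\le j\le L$, have weights $u+b_{ij}$, where $u$ and the $b_{ij}$ are independent indeterminates. We adjoin the $b_{ij}$ to $K$. This is harmless, since a series over $K$ which is rational over $K(b)$ is rational over $K$.

Let $A$ scale the sum $W''$ of the new lines. Then $M$ is the component of $X^A$ with $v''=0$. We use $\Stab_+$ to identify $H(X)\otimes K(u)$ with $\hat H\otimes K(u)$, where
\[
\hat H=\bigoplus_{F\subset X^A}H(F).
\]
Let $\pr_F$ be the projections of $\hat H$ onto the summands.

\begin{prop}\label{loc}
There exist an operator $\Psi=1+O(1/u)$ on $\hat H\otimes\F[[1/u]]$ and symmetric trilinear forms $C_F$ on the modules $H(F)\otimes\F[[1/u]]$ such that
\[
C^X(\alpha,\beta,\gamma)=\sum_F\pm u^{\nu(F)}\,C_F(\pr_F\Psi\alpha,\ \pr_F\Psi\beta,\ \pr_F\Psi\gamma)
\]
and $C_M=C^M+O(1/u)$. If $\theta$ is positive, then $\Psi$ is a power series in $z$, and at $z=0$ the map $\pr_F\Psi$ is $\epsilon_Fu^{-\nu(F)}$ times restriction to $F$.
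\end{prop}

\begin{proof}
\emph{Step 1: localization.} Apply virtual localization \cite{GP} with respect to $A$ to the spaces $\overline{\cM}_{0,3}(X,d)$. An irreducible component of an $A$-fixed stable map either maps to $X^A$ or covers the closure of an orbit. We call components of the second kind edges. An edge carries at most two special points.

There is a unique component of the domain onto which the three marked points project to three distinct points. It is not an edge. Take the maximal connected subcurve which contains this component and maps to $X^A$, say to $F$. The rest of the curve consists of trees attached to this subcurve by edges. Each tree carries at most one marked point. Summing over the trees as in \cite{Gi,Br,FL}, we get
\begin{equation}\label{sum}
C^X(\gamma_1,\gamma_2,\gamma_3)=\sum_F\lla\gamma_1^F(\psi),\gamma_2^F(\psi),\gamma_3^F(\psi)\rra_F .
\end{equation}
The brackets are descendant invariants of $F$ twisted by its normal bundle:
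\[
\lla x_1,\dots,x_k\rra_F=\sum_{m,d}\frac{z^d}{m!}\int_{[\overline{\cM}_{0,k+m}(F,d)]^{vir}}
\frac{\prod_{i\le k}\ev_i^*x_i(\psi_i)\ \prod_{i>k}\ev_i^*t^F(\psi_i)}{e(N_{k+m,d})}.
\]
Here $N_{k+m,d}$ is the virtual bundle with fiber $H^0(f^*N)-H^1(f^*N)$ at a stable map $f$, and unstable terms are omitted. The series $t^F$ and $\gamma^F$ collect the trees without and with a marked point:
\begin{align*}
t^F(\psi)&=e(N)\sum_{\cM}z^d\,\ev_{1*}\frac{[\cM]^{vir}}{e(N^{vir}_{\cM})\,(-\psi_1-\psi)},\\
\gamma^F(\psi)&=\gamma|_F+e(N)\sum_{\cM}z^d\,\ev_{1*}\frac{\ev_2^*\gamma\cap[\cM]^{vir}}{e(N^{vir}_{\cM})\,(-\psi_1-\psi)}.
\end{align*}
In these sums $\cM$ runs over the components of the $A$-fixed locus of $\overline{\cM}_{0,1}(X,d)$, respectively $\overline{\cM}_{0,2}(X,d)$, on which the first marked point lies on an edge and maps to $F$. In particular $d\ne0$, and $\psi_1$ has nonzero $A$-weight. We expand all denominators in powers of $1/u$.

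\emph{Step 2: estimates.} The evaluation maps are proper, because $X$ is proper over an affine variety. So before the parameters are specialized, every coefficient of $t^F$ and $\gamma^F$ is a class in non-localized equivariant cohomology of $F$. Give $u$ and $\psi$ degree $1$ and $z$ degree $0$. Since $c_1(X)=0$, the series $t^F$ has degree $1$ and the map $\gamma\mapsto\gamma^F$ has degree $0$.

For $d\ne0$ the symplectic form gives a reduced obstruction theory, see \cite{BMO,MO}. It differs from the usual one by a trivial line of weight $\pm h$, on which $A$ acts trivially. Hence $[\cM]^{vir}=\pm h[\cM]^{red}$ for every $\cM$ above. Thus $t^F/h$ is a series of degree $0$ in $\psi$ and $u^{\pm1}$ with coefficients of nonnegative degree. It follows that
\begin{equation}\label{t}
t^F(\psi)=h\,c_F(z)\cdot1+O(1/u)
\end{equation}
for a scalar series $c_F(z)$ without constant term.

Next consider the terms of $\gamma^F$ in which the second marked point maps to a component $F'$. Their sum has the form
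\[
h\sum_{m,k}u^{-m}\psi^k\,Y_{m,k}(\gamma|_{F'}),
\]
where $Y_{m,k}$ is an operator of degree $m-k-1$. Both marked points lie on one connected compact curve, so they have the same image in the affine quiver variety. Therefore $Y_{m,k}$ is given by equivariant cycles on the fiber product of $F$ and $F'$. By \eqref{dim}, it vanishes unless its degree is at least $(\dim F-\dim F')/2=\nu(F')-\nu(F)$. So only the terms with
\[
m\ge k+1+\nu(F')-\nu(F)
\]
occur. Now let $\gamma=\Stab_+(\alpha)$ with $\alpha\in\hat H$. By (S1) we have $\gamma|_{F'}=O(u^{\nu(F')})$ for all $F'$, and we conclude that
\begin{equation}\label{leg}
\gamma^F(\psi)=\epsilon_Fu^{\nu(F)}\big(\pr_F\alpha+O(1/u)\big).
\end{equation}
In \eqref{t} and \eqref{leg}, the coefficient of each power of $1/u$ is polynomial in $\psi$.

\emph{Step 3: removing descendants.} By Riemann--Roch, $N_{k,d}$ has a part of rank $\nu(F)+d\cdot c_1(N_+)$ with $A$-weight $1$ and a part of rank $\nu(F)-d\cdot c_1(N_+)$ with $A$-weight $-1$. Hence
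\begin{equation}\label{euler}
e(N_{k,d})=(-1)^{\nu(F)+d\cdot c_1(N_+)}\,u^{2\nu(F)}\big(1+O(1/u)\big).
\end{equation}
Let $\varphi_l$ be a basis of $H(F)$, and let $\varphi^l$ be the dual basis for the pairing $\int_F\alpha\beta/e(N)$. The topological recursion relation reads
\[
\lla x\psi^{k+1},x_2,x_3\rra_F=\sum_l\lla x\psi^k,\varphi_l\rra_F\,\lla\varphi^l,x_2,x_3\rra_F .
\]
Define a linear map $\rho$ by $\rho(x)=x$ and $\rho(x\psi^{k+1})=\sum_l\lla x\psi^k,\varphi_l\rra_F\,\varphi^l$ for $x\in H(F)$. Applying $\rho$ to any argument of a triple bracket does not change the bracket. By \eqref{t} and \eqref{euler}, $\rho$ contains no positive powers of $u$. For $\alpha\in\hat H$ and $x_1,x_2,x_3\in H(F)$ put
\begin{gather*}
\pr_F\Psi\alpha=\epsilon_Fu^{-\nu(F)}\rho\big((\Stab_+\alpha)^F\big),\\
C_F(x_1,x_2,x_3)=(-1)^{\nu(F)}u^{2\nu(F)}\lla x_1,x_2,x_3\rra_F .
\end{gather*}
Then \eqref{sum} becomes the required formula, and \eqref{leg} gives $\Psi=1+O(1/u)$.

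For $F=M$, the bundle $N_+$ is a sum of $L$ copies of each $V_i^*$. Since $L$ is even, the sign in \eqref{euler} does not depend on $d$. So modulo $1/u$ the form $C_M$ is the untwisted triple bracket of $M$ with additional insertions of $hc_M(z)\cdot1$. These insertions contribute nothing by the string equation, and $C_M\equiv C^M$. Finally, the series $t^F$ and $\gamma^F-\gamma|_F$ contain only terms with $d\neq0$, which gives the last assertion.
\end{proof}

Put $P=\Psi^{-1}\pr_M\Psi$. By Lemma \ref{cent} and Proposition \ref{loc}, $P$ is an idempotent of the Bethe algebra of $X$ over $\F((1/u))$. Moreover,
\begin{equation}\label{block}
P\,\B(C^X)=\Psi^{-1}\B(C_M)\Psi,\qquad \dim P\,\B(C^X)=D .
\end{equation}
Let $S$ be the qKZ operator of $W''$, and let $S_{ij}$ be the qKZ operator of the line $W_{ij}$. As operators on $\hat H$, they have entries in $K(u)[z]$.

\begin{lem}\label{proj}
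The operator $P$ is the spectral projector of $S$ for the eigenvalues congruent to $1$ modulo $1/u$. Its entries belong to $K(z)[[1/u]]$.
\end{lem}
\begin{proof}
By (S1), we have $S=\tilde z^{v''}+O(1/u)$ on $\hat H$. The monomial $\tilde z^{v''}$ is equal to $1$ on $H(M)$ and differs from $1$ on the other summands. By Hensel's lemma, the spectral projector $P'$ in question is a polynomial in $S$ over $K(z)[[1/u]]$, and $P'\equiv\pr_M$ modulo $1/u$. The idempotents $P$ and $P'$ commute and are congruent modulo $1/u$. Hence they are equal.
\end{proof}

Let $\cA_\theta$ be the algebra over $K(z)((1/u))$, with unit $P$, generated by the operators $PS_{ij}$. By Theorem \ref{qkz} it is contained in $P\,\B(C^X)$. In particular, $\dim\cA_\theta\le D$.

\subsection{The case of positive $\theta$}

\begin{lem}\label{gen}
If $\theta$ is positive, then $\dim\cA_\theta=D$.
\end{lem}
\begin{proof}
The operators $P$ and $S_{ij}$ are power series in $z$. So it is enough to find $D$ monomials in the $PS_{ij}$ which are linearly independent at $z=0$. We use restriction to the components of $X^A$ as coordinates on $H(X)$. By Proposition \ref{loc}, at $z=0$ the operator $P$ is the projection onto the coordinate $H(M)$.

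Consider the splitting of the framing defined by one line $W_{ij}$. Let $F_0$ be the fixed component on which this line carries the zero dimension vector. It contains $M$. The attracting set of $F_0$ is the locus where $p_i$ vanishes on $W_{ij}$, and this locus is closed. At $z=0$ we have $S_{ij}=\Stab_+\pr_{F_0}\Stab_-^{-1}$. By (S2), this operator multiplies the restriction of a class to $F_0$ by $\pm e(N_-)/e(N_+)$. Here $N_-=\operatorname{Hom}(W_{ij},V_i)$ and $N_+=\operatorname{Hom}(V_i,W_{ij})$. Therefore, at $z=0$, the operator $PS_{ij}$ is multiplication on $H(M)$ by $\pm R_i(u+b_{ij})$, where
\[
R_i(x)=\frac{y_i(x-h/2)}{y_i(x+h/2)},\qquad y_i(x)=\sum_k(-1)^kc_k(V_i)\,x^{v_i-k}.
\]

The coefficient of $x^{-k-1}$ in $\log R_i(x)$ is $-h$ times the $k$-th power sum of the Chern roots of $V_i$, plus a linear combination of lower power sums. Since $h\ne0$, (N2) shows that the Laurent coefficients of $R_1,\dots,R_r$ at infinity generate the algebra $H(M)$.

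Write $R_i(x)=\sum_{m=1}^{D'}f_m(x)\gamma_m$, where the $\gamma_m$ form a basis of the span of the Laurent coefficients of $R_i$. Then $D'\le D\le L$. The scalar rational functions $f_m$ are linearly independent and do not involve $u$ or the $b_{ij}$. So the matrix $(f_m(u+b_{ij}))_{m,j}$ has rank $D'$, and the values $R_i(u+b_{ij})$ have the same span as the $\gamma_m$. Thus these values generate $H(M)\otimes K(u)$, which has dimension $D$.
\end{proof}

\subsection{The general case}
Let $\theta,\theta'$ be any stabilities. By Lemma \ref{phi}(iii), the map $\Phi$ for $X$ acts on $\hat H$ as $\Phi^A$, which does not depend on $u$ or $z$. It intertwines the operators $S$ and $S_{ij}$ for $\theta$ and $\theta'$. By Lemma \ref{proj}, it also intertwines the operators $P$. Hence
\begin{equation}\label{conj}
\Phi^A\cA_\theta(\Phi^A)^{-1}=\cA_{\theta'} .
\end{equation}
By Lemma \ref{gen}, $\dim\cA_\theta=D$ for every $\theta$.

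The elements of $\cA_\theta$ with entries in $K(z)[[1/u]]$ form a saturated submodule of rank $D$. Let $\bar\cA_\theta$ be its reduction modulo $1/u$. Since $P\equiv\pr_M$, this is a $D$-dimensional $K(z)$-subspace of $\End H(M)\otimes K(z)$. We have $\Psi\equiv1$ and $C_M\equiv C^M$ modulo $1/u$. So \eqref{block} shows that every element of $\bar\cA_\theta$ satisfies the identity defining $\B(C^M)$. Comparing dimensions, we get
\[
\bar\cA_\theta\otimes_{K(z)}\F_\theta=\B(C^M).
\]
For $\alpha\in H(M)$, the operator $\alpha\,\star$ is the unique element of this algebra which sends $1$ to $\alpha$. It is the solution of a linear system over $K(z)$, so it belongs to $\bar\cA_\theta$. This proves rationality.

On the summand $H(M)$ the map $\Phi^A$ is the map $\Phi$ for $M$. Hence \eqref{conj} gives $\Phi\bar\cA_\theta\Phi^{-1}=\bar\cA_{\theta'}$. Since $\Phi(1)=1$, we obtain $\Phi\circ(\alpha\,\star)\circ\Phi^{-1}=\Phi(\alpha)\,\star$. The pairing is preserved by Lemma \ref{phi}(i). Theorem \ref{flop} is proved. \qed

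\section{Reality and simplicity of the spectrum}\label{reality}

\subsection{An involution}
Choose bases of the $V_i$ and $W_i$. The transposition map
\[
(B_e,\,B_e^*,\,p_i,\,q_i)\mapsto\big((B_e^*)^t,\,B_e^t,\,q_i^t,\,p_i^t\big)
\]
sends $\mu$ to $\mu^t$. It induces an isomorphism $\tau:M_\theta\to M_{-\theta}$ which extends to the families of Section \ref{stab}. The map $\tau$ commutes with the scaling action, inverts $T_0$, and satisfies $\tau^*V_i=V_i^*$. Define an operator on $H_T^*(M_\theta)$ by
\[
\iota=(-1)^{\deg}\circ\tau^*\circ\Phi_{-\theta,\theta}.
\]
It preserves degrees and satisfies $\iota(f(h,a)\alpha)=f(-h,a)\,\iota(\alpha)$. We write $\star_z$ for the quantum product regarded as a rational function of $z$.

\begin{lem}\label{iota}
We have $\iota^2=1$, $\iota\equiv1\pmod h$, and
\[
\langle\iota\alpha,\iota\beta\rangle=\langle\alpha,\beta\rangle|_{h\to-h}\,.
\]
For admissible parameters, $\iota$ carries the product $\star_z$ at $(h,a)$ to the product $\star_{z^{-1}}$ at $(-h,a)$.
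\end{lem}
\begin{proof}
Transposition is an involution and exchanges the cycles $\Phi_{-\theta,\theta}$ and $\Phi_{\theta,-\theta}$. Hence $\iota^2=1$ by Lemma \ref{phi}(i). The map $(-1)^{\deg}\tau^*$ fixes $a$ and the Chern classes of the $V_i$. So $\iota\equiv1\pmod h$ by Lemma \ref{phi}(ii) and (N2).

The map $\Phi$ preserves the pairing and the product by Theorem \ref{flop}. The isomorphism $\tau$ preserves the pairing and the Gromov--Witten invariants, and changes the degree $d$ of a curve to $-d$. Finally, $(-1)^{\deg}$ respects both structures, because the product is homogeneous and $\dim M$ is even.
\end{proof}

From now on, let $K=\C$, let $h\ne0$ be imaginary, and let all the parameters $a$ be real. Then $\overline{f(h,a)}=f(-h,a)$ for $f\in\Q[h,a]$. So the formula
\[
\sigma(\alpha\otimes c)=\iota(\alpha)\otimes\bar c,\qquad\alpha\in H_T^*(M;\Q),\ c\in\C,
\]
defines an antilinear involution of $H(M)$. Put $n=\dim M$ and
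\[
(\alpha,\beta)=(-1)^{n/2}\langle\alpha,\sigma\beta\rangle .
\]
By Lemma \ref{iota}, this is a nondegenerate Hermitian form.

\subsection{The Hodge--Riemann relations}

\begin{prop}\label{pos}
The form $(\ ,\ )$ is positive definite.
\end{prop}
\begin{proof}
In a basis of $H_T^*(M)$ the form depends continuously on the real parameters $a$, and it is always nondegenerate. So we may assume $a=0$. Put $\varepsilon=h/2$, and let $H^j$ be the part of degree $j$ in $H^*_{\C^\times}(M;\R)$.

By (N1), the fiber $Z=\pi^{-1}(0)$ has dimension at most $n/2$. It is homotopy equivalent to $M$. So $H^*_{\C^\times}(M)$ is generated over $\Q[\varepsilon]$ in degrees at most $n/2$. Let $\C^\times$ act on $\C$ with weight one and put
\[
\bar M=\big((M\times\C)\setminus(Z\times0)\big)/\C^\times .
\]
This is a projective variety of dimension $n$ with finite quotient singularities. It is the union of $M$ and the divisor $E=(M\setminus Z)/\C^\times$. The natural map $H^j\to H^{2j}(\bar M;\R)$ is an isomorphism for $j\le n/2$, since $Z\times0$ has codimension at least $n/2+1$. By (N2), the classes in its image have Hodge type $(j,j)$. This map sends $\varepsilon$ to the class $\eta$ of $E$.

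The class $\eta$ is the pull-back of an ample class under the map
\[
\bar M\to\big((M_0\times\C)\setminus0\big)/\C^\times .
\]
This map is semismall onto its image, because the fiber square of $\bar M$ has dimension $n$ over $M_0$ and dimension at most $n-1$ at infinity. Therefore the hard Lefschetz theorem and the Hodge--Riemann relations hold for $\eta$. For smooth varieties this is the theorem of \cite{dCM}. For quotient singularities it follows from \cite[Theorem 5.3.1]{Sa}, since the shifted constant sheaf is the intersection complex and its direct image is perverse.

For $\gamma\in H^n$ we have $\int_{\bar M}\gamma=\int_M\gamma$. Indeed, apply localization on $\bar M$ to the action of $\C^\times$ on the factor $M$. The fixed locus is $M^{\C^\times}\sqcup E$. The restriction of $\gamma$ to $E$ is a non-equivariant class of degree $n>\dim E$, so it vanishes. Consequently,
\[
\langle\alpha,\beta\rangle=\varepsilon^{2j-n}\int_{\bar M}\alpha\beta\,\eta^{n-2j},\qquad\alpha,\beta\in H^j,\quad j\le n/2 .
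\]
Let $P^j$ be the orthogonal complement of $\varepsilon H^{j-1}$ in $H^j$. It corresponds to the primitive cohomology of $\bar M$. Hence $H^j=P^j\oplus\varepsilon H^{j-1}$, and the form $(-1)^j\int_{\bar M}\alpha\beta\,\eta^{n-2j}$ is positive definite on $P^j$. The spaces $P^j$, $0\le j\le n/2$, are mutually orthogonal, and $H(M)=\bigoplus P^j\otimes\C$.

By Lemma \ref{iota}, the map $\iota$ preserves $\varepsilon H^{j-1}$ and its orthogonal complement $P^j$. Since $\iota\equiv1\pmod\varepsilon$, it is the identity on $P^j$. As $\varepsilon$ is imaginary, $\varepsilon^{2j-n}$ has sign $(-1)^{j-n/2}$. So for nonzero $\alpha\in P^j$,
\[
(\alpha,\alpha)=|\varepsilon|^{2j-n}\,(-1)^j\int_{\bar M}\alpha^2\eta^{n-2j}>0 .\qedhere
\]
\end{proof}

\subsection{The spectrum}

\begin{theorem}\label{real}
Let $M$ be a nonempty quiver variety. Let $h\ne0$ be imaginary and let the parameters $a$ be real. Suppose that $|z_1|=\dots=|z_r|=1$ and that the structure constants are regular at $z$.
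\begin{itemize}
\item[(i)] The involution $\sigma$ is an antilinear automorphism of the ring $(H(M),\star_z)$. The operator adjoint to $\gamma\,\star_z$ is $\sigma(\gamma)\,\star_z$. In particular, classes fixed by $\sigma$ have real eigenvalues.
\item[(ii)] The Bethe algebra is diagonalizable and has simple joint spectrum. Its eigenlines are spanned by idempotents $e_1,\dots,e_D$, which form an orthogonal basis of $H(M)$ and satisfy
\[
\sigma e_k=e_k,\qquad(-1)^{n/2}\int_Me_k>0 .
\]
\end{itemize}
\end{theorem}
\begin{proof}
The structure constants are series in $z$ with coefficients in $\Q[h,a]$. So complex conjugation carries the product $\star_{z^{-1}}$ at $(-h,a)$ to the product $\star_{\bar z^{-1}}$ at $(h,a)$. Since $\bar z^{-1}=z$, Lemma \ref{iota} shows that $\sigma$ is multiplicative. Then
\[
\langle\gamma\star_z\alpha,\sigma\beta\rangle=\langle\alpha,\gamma\star_z\sigma\beta\rangle=\langle\alpha,\sigma(\sigma\gamma\star_z\beta)\rangle ,
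\]
which proves (i).

By Proposition \ref{pos}, the Bethe algebra consists of commuting normal operators on a Hilbert space. So it is diagonalizable. Since $H(M)$ is its regular representation, the ring is isomorphic to $\C^D$ and the joint spectrum is simple. Multiplication by a primitive idempotent $e_k$ is a normal projector, hence self-adjoint. Thus $\sigma e_k=e_k$, and $(e_k,e_l)=\delta_{kl}(-1)^{n/2}\int_Me_k$.
\end{proof}

\begin{cor}\label{ss}
For every quiver, all $v,w$ and every stability, the small quantum cohomology of $M_\theta(v,w)$ is generically semisimple. This holds both in $T$-equivariant and in $\C^\times$-equivariant cohomology.
\end{cor}
\begin{proof}
Take $a=0$ and an imaginary $h\ne0$. The unit torus is Zariski dense, so it contains points at which the structure constants are regular. At such points the discriminant of the trace form of the ring is nonzero by Theorem \ref{real}. Hence the discriminant is a nonzero series in $z$ with coefficients in $\Q[h,a]$, and it remains nonzero at $a=0$.
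\end{proof}

\begin{example}
Take one vertex, no edges, $v=1$, $w=2$ and $a=0$, so that $M=T^*\mathbb P^1$. The classes $1$ and $t=c_1(V)$ are primitive, with $\langle1,1\rangle=2/h^2$ and $\langle t,t\rangle=-1/2$. The quantum relation is $(t+h/2)^2=z(t-h/2)^2$, which is equation \eqref{BAE}. At $z=0$ the ring has a nilpotent element. For imaginary $h\neq0$ and $|z|=1$, $z\ne1$, the two roots are real and distinct.
\end{example}

\section{Weyl group actions on Bethe algebras}\label{W}

Assume that the quiver has no loops. Let $c_{ii}=2$, and for $i\ne j$ let $-c_{ij}$ be the number of edges joining $i$ and $j$. The matrix $(c_{ij})$ defines a Kac--Moody algebra with simple roots $\alpha_i$ and fundamental weights $\omega_i$. The weight attached to $M_\theta(v,w)$ is $\Lambda_\infty=\sum w_i\omega_i-\sum v_i\alpha_i$. Define $s_i*v$ and $s_iz$ by
\[
(s_i*v)_j=v_j+\delta_{ij}\Big(w_i-\sum_kc_{ik}v_k\Big),\qquad(s_iz)_j=z_jz_i^{-c_{ij}}.
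\]
The weight attached to $s_i*v$ is $s_i\Lambda_\infty$. If $z_j=e^{\langle\lambda,\alpha_j^\vee\rangle h}$, then $s_iz$ corresponds to $s_i\lambda$. So the pair $(\Lambda_\infty,\lambda)$ changes as it does under the reproduction procedure of \cite[Section 7]{MV}.

\begin{theorem}\label{weyl}
Let $M_\theta(v,w)$ be nonempty and let the parameters be admissible. For every $i$ there is a linear isomorphism
\[
H(M_\theta(v,w))\to H(M_\theta(s_i*v,w)),
\]
independent of $z$, which preserves the pairing and carries the product $\star_z$ to the product $\star_{s_iz}$. In particular, it maps the eigenlines of the first Bethe algebra bijectively to those of the second.
\end{theorem}
\begin{proof}
The reflection functor \cite{Ma,N2} is a $T$-equivariant isomorphism
\[
M_\theta(v,w)\cong M_{s_i\theta}(s_i*v,w).
\]
It preserves the bundles $V_j$ with $j\ne i$. It replaces $V_i$ by a bundle whose class in non-equivariant $K$-theory is $W_i-\sum_{j\ne i}c_{ij}V_j-V_i$. So a curve of degree $d$ goes to a curve of degree $d'$, where $d'_j=d_j-\delta_{ij}\sum_kc_{ik}d_k$. We have $(s_iz)^{d'}=z^d$. Hence the reflection functor carries $\star_z$ to $\star_{s_iz}$. Compose it with $\Phi_{\theta,s_i\theta}$ and apply Theorem \ref{flop}.
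\end{proof}

\end{document}
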